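\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\AAA}{{\mathbf A}}
\newcommand{\RR}{{\mathbf R}}
\newcommand{\ZZ}{{\mathbf Z}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\frb}{\mathfrak{b}}
\newcommand{\frm}{\mathfrak{m}}
\newcommand{\frn}{\mathfrak{n}}
\newcommand{\frp}{\mathfrak{p}}
\newcommand{\frq}{\mathfrak{q}}
\newcommand{\llb}{[\negthinspace[}
\newcommand{\rrb}{]\negthinspace]}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\trdeg}{trdeg}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{proposition}[lemma]{Proposition}
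\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}

\begin{document}

\title[Minimal log discrepancies on regular threefolds]
{Minimal log discrepancies on regular threefolds: boundedness and the
ACC in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the boundedness conjecture of Musta\c{t}\u{a} and Nakamura, and
Shokurov's ACC Conjecture for minimal log discrepancies, for all
three-dimensional regular local rings with perfect residue field. This covers
smooth threefolds in every positive characteristic and regular arithmetic
threefolds, with bounds that do not depend on the characteristic.
\end{abstract}

\subjclass[2020]{Primary 14B05; Secondary 14E18, 14G17, 14J30}
\keywords{Minimal log discrepancy, ascending chain condition, mixed
characteristic}

\maketitle

\section{Introduction}

Let $(R,\frm)$ be a regular local ring of dimension at least two. An
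\emph{$\RR$-ideal} on $R$ is a formal product
$\fra=\fra_1^{e_1}\cdots\fra_r^{e_r}$ of nonzero ideals, with positive real
exponents. If $E$ is a prime divisor over $R$, appearing with coefficient $k_E$
in the relative canonical divisor, we put
$$a_E(\fra)=k_E+1-\sum_je_j\ord_E(\fra_j).$$
The \emph{minimal log discrepancy} $\mld(\fra)$ is the infimum of these numbers
over the divisors centered at $\frm$. It is either nonnegative or $-\infty$.
A divisor $E$ centered at $\frm$ \emph{computes} it if $a_E(\fra)=\mld(\fra)$,
or if $a_E(\fra)<0$. We write ACC and DCC for the ascending and the descending
chain condition. Our goal is to prove the following.

\begin{theorem}\label{main}
For every set $I\subset\RR_{>0}$ satisfying the DCC, there is an integer $\ell$
with the following property. If $R$ is a regular local ring of dimension three
with perfect residue field, and $\fra$ is an $\RR$-ideal on $R$ with exponents
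in $I$, then $\mld(\fra)$ is computed by a divisor $E$ with $k_E+1\leq\ell$.
\end{theorem}

No characteristic is excluded, and $R$ need not contain a field. For example,
a single $\ell$ works at all closed points of all regular three-dimensional
schemes of finite type over $\ZZ$.

\begin{corollary}\label{cor_main}
Fix a DCC set $I\subset\RR_{>0}$. Let $R$ vary over the rings in
Theorem~\ref{main}, and let $\fra$, $\frb$ vary over the $\RR$-ideals on $R$
with exponents in $I$.
\begin{enumerate}
\item[i)] The set of all $\mld(\fra)$ satisfies the ACC.
\item[ii)] For every $a\geq 0$, the set of $a$-lc thresholds
$\sup\{t\geq 0\mid\mld(\fra\frb^t)\geq a\}$, where $\mld(\fra)\geq a$ and
$\frb$ is nontrivial, satisfies the ACC.
\item[iii)] There is $N$, depending only on $I$, such that
$\mld(\prod_j\fra_j^{e_j})=\mld(\prod_j\frb_j^{e_j})$ whenever $e_j\in I$ and
$\fra_j+\frm^N=\frb_j+\frm^N$ for all $j$.
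\end{enumerate}
\end{corollary}

The ACC for minimal log discrepancies was conjectured by Shokurov, who showed
that together with lower semicontinuity it would imply the termination of flips
\cite{Sho}. The statement of Theorem~\ref{main} was conjectured, on a fixed germ
in characteristic zero and for finite $I$, by Musta\c{t}\u{a} and Nakamura
\cite{MN}. See \cite{Ish1} for the conjecture in arbitrary characteristic,
\cite{HL} for DCC sets, and \cite{Kaw2} for its relation to the assertions in
the corollary. In characteristic zero, Kawakita proved all these statements on
smooth threefolds \cite{Kaw3} (see \cite{Kaw4} and \cite{CL} for singular
threefolds). In positive characteristic, Ishii proved the conjectures on smooth
surfaces \cite{Ish1}. On smooth threefolds she obtained the ACC for log
canonical thresholds, and the finiteness of the set of minimal log discrepancies
when the exponents are fixed \cite{Ish2}. To our knowledge, Theorem~\ref{main}
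and the ACC for minimal log discrepancies on regular threefolds were open both
in positive and in mixed characteristic.

We argue by passing to the limit of a sequence of counterexamples, a method
introduced for log canonical thresholds in \cite{dFM} and \cite{Kol1}. The
difficult case is the one in which the relevant divisors converge to a curve.
Its treatment has the same outline as the last part of Kawakita's proof in
\cite{Kaw3}: one takes a maximal weighted blow-up, uses induction on its slope,
and degenerates to a weighted homogeneous pair. However, Kawakita reaches that
stage using the $\frm$-adic semicontinuity of log canonical thresholds
\cite{dFEM}, the structure of minimal log canonical centers, and the
classification of threefold divisorial contractions, all in characteristic zero.
We use none of these results. Instead, we prove a stronger statement, in which
one coefficient of the boundary may be negative, and on which the induction can
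be run directly. Two further ingredients are needed: jet spaces for rings that
do not contain a field (\S\ref{sec_jets}), and a rigidity statement for weighted
homogeneous pairs in the plane over an imperfect field (\S\ref{sec_surfaces}).

\section{Jets of a regular local ring}\label{sec_jets}

A \emph{divisorial valuation} over a regular local ring $R$ is a valuation
$u=h\cdot\ord_E$, where $h$ is a positive integer and $E$ is a prime divisor on
a regular scheme $Y$, birational and of finite type over $R$. We put
$A_R(u)=h(k_E+1)$. Here $k_E$ is the order along $E$ of the Jacobian ideal
$\Jac_{Y/R}$, the zeroth Fitting ideal of $\Omega_{Y/R}$. We write
$u(\fra)=\sum_je_ju(\fra_j)$, and call $\fra$ \emph{log canonical} (lc) if
$A_R(u)\geq u(\fra)$ for all $u$. We will use the following standard facts (see
\cite{Abh} and \cite[\S 2.1]{Kol2} for the first one).

\begin{enumerate}
\item[(F1)] If $S\supseteq R$ is a regular local ring, birational and
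essentially of finite type over $R$, and $u\geq 0$ on $S$, then
$A_R(u)=A_S(u)+u(\Jac_{S/R})$. If $(y_l)_l$ is a regular system of parameters of
$S$, then $A_S(u)\geq\sum_lu(y_l)$, with equality for monomial valuations. The
valuation ring of $u$ is reached after finitely many quadratic transforms.
\item[(F2)] Let $R\to R^*$ be a local homomorphism of regular local rings of the
same dimension, with $\frm R^*$ maximal and with separable residue field
extension. Quadratic transforms are compatible with this base change. Hence
every divisorial valuation centered at $\frm$ extends to one over $R^*$ with the
same value of $A$. If the residue field extension is algebraic, all divisorial
valuations centered at $\frm R^*$ arise in this way.
\item[(F3)] If $R$ is excellent, of dimension two or three, then every nonzero
ideal has a log resolution. This follows from principalization \cite[\S 4]{CP}
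and embedded resolution of surfaces \cite{CJS}. In particular, $\mld(\fra)$ is
computed by some divisor, and $\fra$ is lc if $\mld(\fra)\geq 0$.
\end{enumerate}

Our goal in this section is to extend to mixed characteristic the correspondence
between valuations and families of jets from \cite{ELM} (see \cite{IR} for
positive characteristic). We use Teichm\"{u}ller expansions, in the spirit of
\cite{Gre}.

Let $R$ be a complete regular local ring with regular parameters
$x_1,\ldots,x_n$, whose residue field $k$ is algebraically closed, of
characteristic $p$. If $p>0$, we can write
$R=W(k)\llb x_1,\ldots,x_n\rrb/(p-g)$, with $g\in(x_1,\ldots,x_n)$. If $p=0$,
everything below should be read with $W(B)=B$, $[b]=b$ and $g=0$, and without
taking perfections. Given a perfect $k$-algebra $B$ and elements $a_{il}\in B$,
we put
$$x_i(t)=\sum_{l\geq 1}[a_{il}]t^l,\qquad V=W(B)\llb t\rrb/\big(p-g(x(t))\big).$$
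We get a homomorphism $\gamma\colon R\to V$ taking $x_i$ to $x_i(t)$. Since $t$
is a nonzero divisor on $V$ and $V/tV=B$, every element of $V$ has a unique
expansion $\sum_{l\geq 0}[b_l]t^l$. We call the $b_l$ its \emph{digits}. They
are functorial in $B$, and the first $N$ digits $b_0,\ldots,b_{N-1}$ of
$\gamma(f)$ only depend on the $a_{il}$ with $l<N$.

Let $J_N$ be the affine space over $k$ with coordinates $a_{il}$, for
$1\leq l<N$. Taking for $B$ the perfection of its coordinate ring, we see that
for $m\leq N$ the condition $\ord_t\gamma(f)\geq m$ defines a closed subset of
$J_N$. For an irreducible closed subset $C\subseteq J_N$, we denote by
$\ord_C(f)$ the value of $\min\{\ord_t\gamma(f),N\}$ at its generic point, and
we put $\codim C=nN-\dim C$.

\begin{proposition}\label{jets}
Let $N\geq 2$.
\begin{enumerate}
\item[i)] For every divisorial valuation $u$ centered at $\frm$, there is an
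irreducible closed $C\subseteq J_N$ with $\ord_C=\min\{u,N\}$ and
$\codim C\leq A_R(u)$.
\item[ii)] For every irreducible closed $C\subseteq J_N$, there is a divisorial
valuation $u$ centered at $\frm$ with $\ord_C=\min\{u,N\}$ and
$A_R(u)\leq\codim C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\kappa\supseteq k$ be an algebraically closed field, let $V$ be a quotient
of $W(\kappa)\llb t\rrb$ that is a discrete valuation ring with uniformizer $t$,
and let $\gamma\colon R\to V$ be a local $W(k)$-algebra homomorphism with
$\gamma(\frm)\neq 0$. This is the homomorphism attached above to the digits of
the $\gamma(x_i)$. Consider the quadratic transforms
$R=S_0\subset S_1\subset\cdots$ to which $\gamma$ extends as a local
homomorphism. We stop if we reach a ring of dimension one.

Let $S$ be one of these rings, of dimension $d$. Choose regular parameters
$y_1,\ldots,y_d$, and lifts $y_{d+1},\ldots,y_n$ of a separating transcendence
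basis of the residue field over $k$. In this proof, the field \emph{generated}
by a subset of $\kappa$ is the smallest algebraically closed subfield containing
that subset and $k$. Let $\kappa_N(S)$ be the field generated by the first $N$
digits of all elements of $\gamma(S)$. Note that if an algebraically closed
field $\kappa'\supseteq k$ contains the first $N$ digits of $p$, then the
elements of $V/t^NV$ with digits in $\kappa'$ form an Artinian local subring
$V'_N$, namely the image of $W(\kappa')[t]$.

\emph{Step 1. The field $\kappa_N(S)$ is generated by the first $N$ digits of
$y_1,\ldots,y_n$.} This is clear for $N=1$, and we use induction. Let $\kappa'$
be the field generated by these digits. If $f=\sum_{i\leq d}y_if_i$, then
$\gamma(f)/t=\sum_i(\gamma(y_i)/t)\gamma(f_i)$ has its class in $V'_{N-1}$. Thus
all elements of $\frm_S$, and in particular $p$, have their first $N$ digits in
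$\kappa'$. The inverse image $S'\subseteq S$ of $V'_N$ is therefore a subring
containing $\frm_S$, and $S'/\frm_S$ is a field over which $S/\frm_S$ is finite
and separable. Hensel's Lemma in $V'_N$ gives $S'=S$.

It follows that $c_N(S):=nN-\trdeg_k\kappa_N(S)$ is nonnegative and
nondecreasing in $N$. Let $c(S)\leq\infty$ be its limit.

\emph{Step 2. If $S^+$ is the next quadratic transform and
$h=\ord_t\gamma(\frm_S)$, then $c(S)=c(S^+)+(d-1)h$.} We may assume that
$\gamma(y_1)$ has order $h$. Put $y'_i=y_i/y_1$ for $2\leq i\leq d$, and
$y'_i=y_i$ otherwise. The field $\kappa'$ generated by the first $N$ digits of
the $y'_i$ is $\kappa_N(S^+)$. Indeed, by induction it contains
$\kappa_{N-1}(S^+)$. Hence it contains the first $N$ digits of $y_i=y_1y'_i$, as
in Step 1, and so it contains $\kappa_N(S)$. Then $V'_N$ is a local ring
containing the image of $S[y'_2,\ldots,y'_d]$, and therefore that of $S^+$.

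Multiplying and dividing by the unit $\gamma(y_1)/t^h$, we deduce that
$\kappa_{N+h}(S)$ is generated by the first $N$ digits of $y'_2,\ldots,y'_d$ and
the first $N+h$ digits of the other $y'_i$. This gives
$$c_N(S^+)\leq c_{N+h}(S)-(d-1)h\leq c_{N+h}(S^+),$$
and we let $N$ go to infinity.

\emph{Step 3.} If $c(R)$ is finite, then by Step 2 the sequence ends with a
discrete valuation ring $S$. Whenever it so ends, $u=\ord_t\circ\gamma$ is
divisorial, and since $\Jac_{S^+/S}=(y_1^{d-1})$ in Step 2, we have
\begin{equation}\label{eq_c}
c(R)-A_R(u)=c(S)-u(\frm_S)\geq 0.
\end{equation}
For ii), choose $\gamma$ such that its digits give the generic point of $C$, and
the remaining digits are independent variables. Then $c(R)=\codim C$, and
(\ref{eq_c}) applies.

For i), let $S$ be the valuation ring of $u$. We write
$\widehat S=\Lambda\llb y_1\rrb/(p-g')$, where $g'\in(y_1)$ and $\Lambda$ is a
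finite unramified extension of the completion of $W(k)[y_2,\ldots,y_n]_{(p)}$.
Send each $y_i$ to a series $\sum_l[b_{il}]t^l\in W(\kappa)\llb t\rrb$, where
$b_{1l}=0$ for $l<u(y_1)$, where $b_{i0}$ is the residue of $y_i$, and where all
other $b_{il}$ are independent variables. By Hensel's Lemma this extends to
$\Lambda\llb y_1\rrb$, and dividing by the image of $p-g'$ we get
$\gamma\colon S\to V$. It induces $u$, and $c(S)=u(\frm_S)$. Hence
$c_N(R)\leq c(R)=A_R(u)$, and we take for $C$ the closure of the corresponding
point of $J_N$.
\end{proof}

From now on, a \emph{germ} is an excellent regular local ring of dimension
three with algebraically closed residue field. The argument of \cite{EMY} gives
the case of inversion of adjunction that we need.

\begin{corollary}\label{adj}
Let $S$ be a germ with regular parameters $y_1,y_2,y_3$, and let
$1\leq s\leq 3$. Suppose that $f_j\in S$ is congruent modulo $(y_1,\ldots,y_s)$
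to a unit times $\prod_{l>s}y_l^{\alpha_{jl}}$, and that $e_j\geq 0$ satisfy
$\sum_je_j\alpha_{jl}\leq 1$ for all $l>s$. Then every divisorial valuation $u$
over $S$ satisfies
$$A_S(u)\geq\sum_{l\leq s}u(y_l)+\sum_je_ju(f_j).$$
\end{corollary}

\begin{proof}
By (F3) and (F2) we may assume that $u$ is centered at the maximal ideal and
that $S$ is complete. For $N\gg 0$, consider the locus in $J_N$ where each $f_j$
and each $y_l$ has order at least its value under $u$. It has a component $C$
with $\codim C\leq A_S(u)$. This component is preserved by the substitutions
$t\mapsto[\lambda]t$, hence it contains the origin. Setting all digits of
$y_1,\ldots,y_s$ equal to zero, we find an irreducible closed $D\subseteq C$ with
$$sN+\sum_{l>s}\ord_D(y_l)\leq\codim D\leq A_S(u)+\sum_{l\leq s}(N-u(y_l)).$$
Since $u(f_j)\leq\ord_D(f_j)\leq\sum_{l>s}\alpha_{jl}\ord_D(y_l)$, the assertion
follows.
\end{proof}

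\section{Limits of germs}\label{sec_limits}

We fix a nonprincipal ultrafilter on the positive integers. The expression
``for almost all $i$'' and all limits refer to it. Given germs $(R_i,\frm_i)$,
let $\cR$ be their ultraproduct, and let $\cI$ be the intersection of the powers
of its maximal ideal. The \emph{limit} of the $R_i$ is $R=\cR/\cI$ (the
cataproduct of \cite{Sch}). It is a complete germ, and $R/\frm^N$ is the
ultraproduct of the $R_i/\frm_i^N$.

If $(f_i)_i$ maps to $f\in R$, we call $f$ its limit, and the $f_i$ \emph{lifts}
of $f$. The limit of ideals $\fra_i\subseteq R_i$ is the ideal $\fra$ consisting
of the limits of their elements. If $\fra$ is contained in the ideal generated
by finitely many given elements, then for every $N$ and almost all $i$, the
ideal $\fra_i$ is contained in the ideal generated by their lifts and
$\frm_i^N$.

Fix regular parameters $x,y,z$ of $R$, together with lifts. A divisorial
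valuation $u$ over $R$ is \emph{admissible} if $u(z)=u(\frm)>0$, and similarly
over $R_i$. A \emph{chart} is a regular, finitely generated $R$-subalgebra $B$
of the fraction field of $R$, such that $\frm B=zB$ and
$\Spec B[1/z]\to\Spec R$ is an open immersion. Since $R$ is factorial, we have
$B[1/z]=R[1/D]$ for some $D\in R$. We choose generators
$g_1/D_1,\ldots,g_m/D_m$ of $B$, with each $D_l$ a power of $z$ or of $D$, among
which are $x/z$, $y/z$, and some $z^L/D$. Lifting numerators and denominators,
we get algebras $B_i\supseteq R_i$ and $\cB\subseteq\cR[1/zD]$, and a surjection
$\cB\to B$. We lift elements of $B$, and of its localizations, using this
surjection.

\begin{lemma}\label{chart}
Let $S$ be the local ring of $B$ at a maximal ideal
$$\frn=(x,y,z,\ g_1/D_1-\tau_1,\ldots,g_m/D_m-\tau_m),\qquad\tau_l\in R.$$
For almost all $i$, the lifts of these elements generate a maximal ideal of
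$B_i$, whose local ring $S_i$ is a germ. The limit of the $S_i$ is $\widehat S$,
and $\Jac_{S_i/R_i}$ is generated by a lift of a generator of $\Jac_{S/R}$.
Moreover, if $f\in S$ divides a power of $z$ and $g=fh$ in $S$, then
$g_i\in f_i(h_i+z_iS_i)$ for almost all $i$.
\end{lemma}

\begin{proof}
We have $\cI=(x,y,z)\cI$, hence $\cI\cB=z\cI\cB$. Since $D$ divides $z^L$ in
$\cB$, we get $\cI\cB=\cI[1/zD]$, and this is the kernel of $\cB\to B$. In
particular, an equality in $S$ lifts to a congruence modulo any given power of
$z_i$. Applying this to $z^a=ff'$ and to $g=fh$ will give the last assertion,
once the $S_i$ are constructed.

Write $S=R[T_1,\ldots,T_m]_{\frq}/(h_1,\ldots,h_m)$, where the $h_l$ are
relations between our generators. By the above description of the kernel, they
lift to relations in $\cR[T]$ between the generators of $\cB$. They are linearly
independent modulo $\frq^2$, so the rings
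$S'_i=R_i[T]_{\frq_i}/(h_{1,i},\ldots,h_{m,i})$ are germs for almost all $i$,
with limit $\widehat S$.

Put $\theta_l=D_lT_l-g_l$. There are an integer $a$ and a square matrix $M$ over
$\cR[T]$ such that $(zD)^a(h_l)_l=M\cdot(\theta_l)_l$. Differentiating, we see
that $\det M$ is nonzero in $S$. Hence $\det M$ and $zD$ have nonzero images in
the domain $S'_i$, for almost all $i$. Therefore the $\theta_l$ vanish in
$S'_i$, and $R_i[T]\to S'_i$ factors through $B_i$. This identifies $S'_i$ with
a local ring $S_i$ of $B_i$. The Jacobian ideals are generated by
$\det(\partial h/\partial T)$ and by its lifts.
\end{proof}

\begin{corollary}\label{lift}
For every admissible valuation $u$ over $R$, there are admissible valuations
$u_i$ over $R_i$ such that $A_{R_i}(u_i)=A_R(u)$ for almost all $i$, and
$\lim_iu_i(\fra_i)=u(\fra)$ for all ideals $\fra_i$ with limit $\fra$.
\end{corollary}

\begin{proof}
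Write $u=h\cdot\ord_E$. A small affine neighborhood of the generic point of $E$
is a chart, on which $E$ is regular and is the zero set of $z$. Let $y_1$ define
$E$ at a closed point, and put $u_i=h\cdot\ord_{y_{1,i}}$ on $S_i$. By
Lemma~\ref{chart}, every nonzero element of $S$ has the same order as its lifts,
for almost all $i$. Lifts of zero have order tending to infinity. Both
assertions follow.
\end{proof}

Suppose, conversely, that we are given admissible valuations $u_i$ over $R_i$.
The \emph{kernel} of this sequence is the prime ideal
$$\frp=\{f\in R\mid\lim_iu_i(f_i)/u_i(z_i)=\infty\}.$$
It does not contain $z$. The rule $f\mapsto(u_i(f_i))_i$ defines a valuation $v$
dominating $R/\frp$, with values in the ultrapower of $\ZZ$. All values of $v$
on nonzero elements are bounded by multiples of $v(z)=v(\frm)$.

Let $B$ be a chart such that $D\notin\frp$ and $v$ has a center on $\Spec B$.
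Then $u_i\geq 0$ on $B_i$ for almost all $i$. Choosing a closed point in the
closure of the center of each $u_i$, we get a closed point $\frn$ in the closure
of the center of $v$, such that $u_i\geq 0$ on the corresponding germs $S_i$.

\section{Log canonical centers on surfaces}\label{sec_surfaces}

In this section $T$ is an excellent regular local ring of dimension two, with
arbitrary residue field. Let $\fra=\prod_j\fra_j^{e_j}$ be a nontrivial
$\RR$-ideal on $T$, and let $c$ be its log canonical threshold. Given regular
parameters $x,y$ and $\rho\geq 1$, we denote by $w_\rho$ the monomial valuation
with $w_\rho(x)=\rho$ and $w_\rho(y)=1$, and we call $\rho$ its \emph{slope}. We
say that it \emph{computes} $c$ if $c\,w_\rho(\fra)=1+\rho$. Over an
algebraically closed field, the next lemma is well known (see \cite{Kaw1} and
\cite{Ish1}).

\begin{lemma}\label{monomial}
Either $c$ is computed by some $w_\rho$, in suitable parameters, or there is a
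regular parameter $x$ with $c\ord_x(\fra)=1$.
\end{lemma}

\begin{proof}
Fix $x,y$. For coprime positive integers $w=(w_1,w_2)$, we also write $w$ for
the monomial valuation with these weights. Let $G_j$ be the greatest common
divisor of the initial forms of degree $w(\fra_j)$ of the elements of $\fra_j$.
Factor
$$\prod_jG_j^{ce_j}=x^ay^b\prod_\pi\pi^{\gamma_\pi},$$
and call $w$ \emph{bad} if some $\gamma_\pi>1$. In this case
$\deg\pi<c\,w(\fra)\leq w_1+w_2$. Since $w_1w_2$ divides $\deg\pi$, after
possibly exchanging $x$ and $y$ we have $w=(m,1)$ and $\pi=x-\lambda y^m$.

Replace $x$ by a lift of $\pi$. Now $a>1$ for $w$, hence also for every $w'$
with $w'_1/w'_2\leq m$. Such a $w'$ is not bad, since otherwise
$c\,w'(\fra)>w'_1+w'_1w'_2$. Every bad weight is thus of the form $(m',1)$ with
$m'>m$, and we repeat. At each step $am\leq m+1$, and $a>1$ lies in the discrete
set $\sum_jce_j\ZZ_{\geq 0}$. Hence the process stops, and we may assume that no
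weight is bad.

Blow up the closed point, and then nodes of the reduced total transform $\Sigma$
of $(xy=0)$, until all $\fra_j$ are generated by monomials at all nodes. After
removing the components of $\Sigma$ from the pull-back of $\fra^c$, we get an
$\RR$-ideal $\frb$ that is trivial at the nodes. Its restriction to an
exceptional curve has order at most one at every point, these orders being the
$\gamma_\pi$. By inversion of adjunction on regular surfaces (an immediate
induction on point blow-ups), $\frb$ together with the boundary $\Sigma$ is lc.

Let $u$ be a divisorial valuation with $A_T(u)=c\,u(\fra)$. If its center lies
in $\Sigma$, it follows that some component of $\Sigma$ satisfies the same
equality, and we are done. Otherwise $u$ corresponds to a curve in $\Spec T$
having coefficient one in $\fra^c$. Either this curve is regular, or $w_1$, the
valuation of slope one, computes $c$.
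\end{proof}

If the first alternative holds, we say that $\fra$ is \emph{punctual}, of
\emph{type} $(c,\rho)$, where $\rho$ is the smallest slope of a valuation
computing $c$, over all choices of parameters. This minimum exists and is
rational. Indeed, in given parameters the smallest slope is either $1$ or a
break point of one of the functions $\rho\mapsto w_\rho(\fra_j)$, and so its
denominator is at most $\max_j\ord(\fra_j)$. These notions only depend on the
completion of $T$.

\begin{lemma}\label{acc2}
For fixed $e_1,\ldots,e_r$, the set of all types satisfies the ACC with respect
to the lexicographic order.
\end{lemma}

\begin{proof}
Given an infinite sequence of punctual $\RR$-ideals, consider the Newton
polygons of their factors, in parameters realizing the types. Every sequence of
monomial ideals has a nonincreasing subsequence \cite{Mac}. Hence there are a
term $\fra$ and a later term $\fra'$ such that
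$w_\sigma(\fra')\geq w_\sigma(\fra)$ for all slopes $\sigma$. Then $c'\leq c$,
and if equality holds, $w_\rho$ computes $c'$, so that $\rho'\leq\rho$.
\end{proof}

The following lemma says that adding terms of lower degree to a weighted
homogeneous pair improves its type, unless this amounts to a change of
coordinates.

\begin{lemma}\label{rigid}
Let $K$ be an infinite field, let $\rho\geq 1$ be rational, and grade $K[x,y]$
by $\deg x=\rho$ and $\deg y=1$. Let $L_j$ be nonzero vector spaces of
polynomials of degree $\leq d_j$, and let $\frb=\prod_j(L_j)^{c_j}$, where
$c_j>0$ and $\sum_jc_jd_j=1+\rho$. If $\rho>1$, assume that there are
$f_j\in L_j$ whose parts $f_j^0$ of degree $d_j$ satisfy
$\sum_jc_j\ord_y(f_j^0)<1$.

Suppose that at a closed point $Q\in\AAA^2_K$ the $\RR$-ideal $\frb$ is
punctual, of type $(1,\rho')$ with $\rho'\leq\rho$. Then $Q$ is defined by
$$X=x-\varphi(y),\qquad Y=y-\beta,$$
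with $\beta\in K$ and $\varphi\in K[y]$ of degree $<\rho$, and every element of
$L_j$ is homogeneous of degree $d_j$ in $X$ and $Y$.
\end{lemma}

\begin{proof}
Let $v$ be a monomial valuation at $Q$ of slope $\rho'$, with $v(\frb)=1+\rho'$,
and let $\delta=[K(Q):K]$. For coprime polynomials $g$ and $h$, the length
$(g\cdot h)_Q$ of $\mathcal{O}_Q/(g,h)$ satisfies
\begin{equation}\label{bezout}
\frac{v(g)v(h)}{\rho'}\leq(g\cdot h)_Q\leq\frac{\deg g\cdot\deg h}{\delta\rho}.
\end{equation}
Both inequalities reduce to the unweighted ones after extracting roots of the
parameters. Choose general $f_j\in L_j$, and write
$\prod_jf_j^{c_j}=\prod_hh^{\gamma_h}$ up to a constant, with the $h$
irreducible. We have
\begin{equation}\label{sums}
\sum_h\gamma_h\deg h\leq 1+\rho,\qquad\sum_h\gamma_hv(h)\geq 1+\rho'.
\end{equation}

\emph{Step 1. We have $\rho'=\rho$, and $v(h)=\deg h$ whenever $\gamma_h>0$.} If
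$\rho=1$, this follows from (\ref{sums}), since $v=\ord_Q\leq\deg$. Suppose that
$\rho>1$, and let $g\in K[y]$ be the irreducible polynomial vanishing at $Q$. It
is a regular parameter at $Q$, so $\theta:=v(g)$ lies in $[1,\rho']$. Put
$\gamma=\gamma_g\geq 0$. By assumption, $\gamma\deg g<1$. For $h\neq g$ we have
$\theta v(h)/\rho'\leq(g\cdot h)_Q\leq\deg_xh\leq\deg h/\rho$, where $\deg_x$ is
the usual degree in $x$. Summing over $h$ gives the middle inequality in
$$1+\frac{1-\gamma}{\rho'}\leq\frac{\theta(1+\rho'-\gamma\theta)}{\rho'}
\leq\frac{1+\rho-\gamma\deg g}{\rho}\leq 1+\frac{1-\gamma}{\rho}.$$
The first one holds because the difference of its two sides is
$(\theta-1)(1+\rho'-\gamma(1+\theta))/\rho'$. As $\rho'\leq\rho$ and $\gamma<1$,
we have equality everywhere. Therefore $\rho'=\rho$ and $\theta=1$. Moreover,
$\deg g=1$ if $\gamma>0$, and all other factors satisfy
$v(h)=\deg h=\rho\deg_xh$.

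\emph{Step 2. We have $\delta=1$.} Suppose that $\delta\geq 2$. By
(\ref{bezout}), there is at most one irreducible polynomial $h$, up to scalars,
with $v(h)\geq\deg h$. By Step 1 it is the only factor of the $f_j$. Since the
$f_j$ are general and $\frb$ is lc at $Q$, we have $\gamma_h\leq 1$, hence
$\deg h\geq 1+\rho$. It follows that $\deg_xh\geq 2$ (when $\rho=1$, after a
general linear change of coordinates).

The polynomials $h'$ with $\deg_xh'\leq 1$ and $\deg h'<\delta\rho$ form a space
of dimension $\lceil\delta\rho\rceil+\lceil(\delta-1)\rho\rceil$. This is larger
than $\delta\lceil\rho\rceil$: the case $\rho=1$ is clear, and for $\rho>1$ the
two terms are at least $\delta(\lceil\rho\rceil-1)+1$ and $\delta$. On the other
hand, $v(h')\geq\rho$ imposes $\delta\lceil\rho\rceil$ linear conditions. Hence
some nonzero $h'$ as above has $v(h')>\deg h'/\delta$. One of its irreducible
factors satisfies the same inequality, and it is different from $h$. This
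contradicts (\ref{bezout}).

\emph{Step 3.} Now $Q$ is a rational point. Let $\beta=y(Q)$, so that $v(Y)=1$.
If $\rho=1$, take $\varphi=x(Q)$. If $\rho>1$, let $\xi$ be the parameter of
weight $\rho$ that defines $v$. Then $Y$ is a uniformizer on $(\xi=0)$, so we
can choose $\varphi$ of degree $<\rho$ with $X\in(\xi,Y^{\lceil\rho\rceil})$. In
both cases $v$ is the monomial valuation of slope $\rho$ in $X,Y$, and the
degree of a polynomial can be computed in these coordinates. Thus
$v(f)\leq\deg f\leq d_j$ for all nonzero $f\in L_j$. Since
$v(\frb)=\sum_jc_jd_j$, these are equalities, which means that $f$ is
homogeneous of degree $d_j$.
\end{proof}

\section{The proof of the boundedness theorem}

A \emph{marked germ} $P=(R,z,\fra_1,\ldots,\fra_r)$ consists of a germ, an
element $z\in\frm\smallsetminus\frm^2$, and $r$ ideals. For $e\in\RR_{\geq 0}^r$,
$q\in\RR$ and an admissible valuation $u$, we put
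$$\lambda^P_{e,q}(u)=A_R(u)-\sum_je_ju(\fra_j)-q\,u(z).$$
We say that $P$ is \emph{$(e,q)$-lc} if all $\fra_j$ are nonzero and
$\lambda^P_{e,q}(u)\geq 0$ for all admissible $u$. It is important that $q$ may
be negative. We fix $e\in\RR_{>0}^r$ and write $\fra=\prod_j\fra_j^{e_j}$.
Theorem~\ref{main} will follow easily from the next statement.

\begin{proposition}\label{key}
Let $P_i$ be marked germs whose limit $P$ is $(e,q)$-lc, and let $u_i$ be
admissible valuations over $R_i$. There is an admissible valuation $u$ over $R$
such that for almost all $i$ we have
\begin{equation}\label{goal}
\lambda^P_{e',q'}(u)\leq\lambda^{P_i}_{e',q'}(u_i)
\quad\text{for all }\,0\leq e'\leq e\,\text{ and }\,q'\leq q.
\end{equation}
\end{proposition}

We call \emph{counterexample} a sequence $(P_i,u_i)_i$ which, for some $q$,
satisfies the hypothesis of the proposition but not its conclusion. Below, $e'$
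and $q'$ are as in (\ref{goal}) unless we say otherwise. Note that
$\lambda^P_{e',q'}\geq\lambda^P_{e,q}\geq 0$. We denote by $\frp$ and $v$ the
kernel and the valuation attached to $(u_i)_i$ in \S\ref{sec_limits}.

\begin{lemma}\label{height}
The kernel of a counterexample has height two.
\end{lemma}

\begin{proof}
Suppose that $\frp$ has height at most one. Let $Y$ be a log resolution of
$\frm\fra_1\cdots\fra_r$. If $\frp\neq 0$, we include $\frp$ in this product and
denote by $H$ the strict transform of $V(\frp)$. If $\frp=0$, all mentions of
$H$ should be ignored. Since $Y\to\Spec R$ is an isomorphism over $\frp$, the
valuation $v$ has a center $\eta$ on $Y$. Call a component of the normal
crossing divisor \emph{vertical} if it maps to the closed point.

We can arrange that the only nonvertical component through $\eta$ is $H$.
Indeed, let $F$ be another one, and let $E$ be a vertical component through
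$\eta$ whose equation has the largest value $v(E)$. Then $v(F)\leq Lv(E)$ for
some integer $L$. After blowing up $E\cap F$, either the center leaves $F$, or
$v(F)$ drops by $v(E)$ and the new vertical component has value $v(E)$. Hence
the center leaves $F$ after at most $L$ steps.

A small affine neighborhood of $\eta$, meeting only the components through
$\eta$, is now a chart with $D\notin\frp$. We get germs $S$ and $S_i$ as at the
end of \S\ref{sec_limits}, with $u_i\geq 0$ on $S_i$. Choose regular parameters
of $S$ such that $y_1,\ldots,y_s$ define the vertical components
$E_1,\ldots,E_s$, and $y_{s+1}$ defines $H$. The valuations $\ord_{E_l}$ are
admissible, and so are the monomial valuations with positive weights. Letting
the weight of $y_{s+1}$ go to infinity, we see that $\ord_H(\fra)\leq 1$.

Choose $f_j\in\fra_j$ generating $\fra_jS$, and lifts $f_{j,i}\in\fra_{j,i}$. By
Lemma~\ref{chart}, $z_i$ and $\Jac_{S_i/R_i}$ are given by the same monomials in
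$y_{1,i},\ldots,y_{s,i}$ as their limits. Similarly, $f_{j,i}$ is the product of
$\prod_{l\leq s}y_{l,i}^{\ord_{E_l}(\fra_j)}$ with an element congruent modulo
$z_i$ to a unit times $y_{s+1,i}^{\ord_H(\fra_j)}$. Corollary~\ref{adj} gives
$$\lambda^{P_i}_{e',q'}(u_i)\geq
\sum_{l\leq s}\lambda^P_{e',q'}(\ord_{E_l})\cdot u_i(y_{l,i}).$$
Since $u_i(z_i)>0$, there is $l$ with $u_i(y_{l,i})\geq 1$ for almost all $i$.
Then $u=\ord_{E_l}$ satisfies (\ref{goal}), a contradiction.
\end{proof}

Given regular parameters $x,y,z$ of a germ $R$ and integers $a,b\geq 0$, we
denote by $R\langle a,b\rangle$ the localization of $R[x/z^a,y/z^b]$ at
$(x/z^a,y/z^b,z)$. This is a germ, with Jacobian ideal $(z^{a+b})$ over $R$. Its
admissible valuations are those admissible valuations $u$ over $R$ for which
$u(x)\geq(a+1)u(z)$ and $u(y)\geq(b+1)u(z)$. The order along $z$ on
$R\langle a,b\rangle$ is the monomial valuation $\nu_{a,b}$ with weights
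$(a,b,1)$.

\begin{lemma}\label{normal}
Given a counterexample and regular parameters $\bar x,\bar y$ of $R_\frp$, we
can replace it by a counterexample in which $\frm=(x,y,z)$ and $\frp=(x,y)$,
with $x,y$ equal to $\bar x,\bar y$ up to units at $\frp$. The replacement
preserves the completion of $R_\frp$ with its ideals. For every $t>0$, it also
preserves the property that the limit is $(te,q)$-lc for some $q$.
\end{lemma}

\begin{proof}
The ring $R/\frp$ is a complete local domain of dimension one, and the valuation
ring of $v$ is its normalization $O$. After blowing up finitely many times the
closed point on the strict transform of $V(\frp)$, we get a germ with regular
parameters $\xi,\eta,\zeta$, in which this curve is defined by $(\xi,\eta)$ and
$\frm$ is generated by $z$, a unit times a power of $\zeta$.

We may assume that $\bar x,\bar y\in\frp$. Write
$(\bar x,\bar y)^t=M(\xi,\eta)^t$, and let $a$ be the order of $\det M$ in $O$.
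Pass to the germ with parameters $\xi/\zeta^{a+1},\eta/\zeta^{a+1},\zeta$. There
$\det M$ is a unit times $\zeta^a$, and some entry of $M$ is a unit times a
power of $\zeta$ and divides the other entries. Hence $M$ has a Smith normal
form: there are parameters $\xi',\eta',\zeta$, integers $b\leq b'$ and an
invertible matrix $U$ with
$(\bar x,\bar y)^t=U(\zeta^b\xi',\zeta^{b'}\eta')^t$. Let $S$ be the germ with
parameters $\xi'/\zeta^{b'-b},\eta',\zeta$. Then $x=\bar x/\zeta^{b'}$,
$y=\bar y/\zeta^{b'}$ and $\zeta$ are regular parameters of $S$, and
$S/(x,y)=O$.

The germ $S$ is the local ring of a chart at the center of $v$. Consider the
marked germs $P_i^*=(S_i,\zeta_i,\fra_{j,i}S_i)$, whose limit is
$P^*=(\widehat S,\zeta,\fra_j\widehat S)$. The $u_i$ are admissible over the
$S_i$, with kernel $(x,y)$. If $zS=(\zeta^m)$ and $\Jac_{S/R}=(\zeta^{m'})$,
then $\lambda^{P}_{e',q'}=\lambda^{P^*}_{e',mq'-m'}$ on the admissible
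valuations over $\widehat S$, for arbitrary $e'$ and $q'$, and these valuations
are admissible over $R$. By Lemma~\ref{chart}, the same holds for $P_i$ and
$P_i^*$. Therefore $(P_i^*,u_i)_i$ has the required properties.
\end{proof}

\begin{lemma}\label{punctual}
In a counterexample, $\fra R_\frp$ is nontrivial and punctual. If $(c,\rho)$ is
its type, and $P$ is $(te,q)$-lc for some $t>0$ and some $q$, then $t\leq c$. In
particular, $c\geq 1$.
\end{lemma}

\begin{proof}
Suppose that the first assertion fails. By Lemmas~\ref{monomial} and
\ref{normal}, we may assume that $\frp=(x,y)$, and that either $\fra R_\frp$ is
trivial, or its threshold $c$ satisfies $c\ord_x(\fra)=1$. Let
$\alpha_j=\ord_x(\fra_j)$, and let $\beta_j$ be the order along $y$ of the image
of $x^{-\alpha_j}\fra_j$ in $R/(x)$. Put $\nu=\nu_{M^2,M}$, with $M\gg 0$. From
$\lambda^P_{e,q}(\nu)\geq 0$ we get $\sum_je_j\alpha_j\leq 1$. We also have
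$\sum_je_j\beta_j\leq\sum_je_j\alpha_j$: in the trivial case both sides vanish,
and otherwise $c\sum_je_j\beta_j\leq 1$, since $\fra^c$ is lc at $\frp$.

There are $f_j\in\fra_j$ such that in $R\langle M^2,M\rangle$ the element
$f_j/z^{\nu(\fra_j)}$ is congruent modulo $z$ to a unit times
$(x/z^{M^2})^{\alpha_j}(y/z^M)^{\beta_j}$. For almost all $i$ the same holds for
their lifts in $\fra_{j,i}$, and $u_i$ dominates $R_i\langle M^2,M\rangle$.
Corollary~\ref{adj} gives
$\lambda^{P_i}_{e',q'}(u_i)\geq\lambda^P_{e',q'}(\nu)\cdot u_i(z_i)$, so $\nu$
satisfies (\ref{goal}), a contradiction.

For the second assertion, we may assume by Lemma~\ref{normal} that $c$ is
computed by a monomial valuation in $x,y$. Let $w$ be a multiple of it with
integer weights $w_1,w_2$. For every $n\geq 1$ we have
$$0\leq\lambda^P_{te,q}(\nu_{nw_1,nw_2})\leq 1-q+n(c-t)w(\fra),$$
hence $t\leq c$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{key}]
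Suppose that counterexamples exist. By Lemmas~\ref{punctual} and \ref{acc2}, we
can choose one whose type $(c,\rho)$ is lexicographically maximal. Write
$\rho=w_1/w_2$, with $w_1,w_2$ positive integers. By Lemma~\ref{normal} we may
assume that $\frm=(x,y,z)$ and $\frp=(x,y)$, and that the monomial valuation $w$
with weights $(w_1,w_2,0)$ satisfies
$$c\sum_je_jd_j=w_1+w_2,\qquad\text{where } d_j=w(\fra_j).$$
We write $\nu_n$ for $\nu_{nw_1,nw_2}$ and $R\langle n\rangle$ for
$R\langle nw_1,nw_2\rangle$. We also put $O=R/\frp$ and
$\sigma(e')=w_1+w_2-\sum_je'_jd_j$.

\emph{Step 1. A maximal blow-up.} Say that $n\geq 0$ is \emph{attained} at $i$
if there are regular parameters $x_i,y_i,z_i$ of $R_i$, the last one being the
given element, for which
\begin{equation}\label{attained}
\nu_n(\fra_{j,i})\geq nd_j\ \text{ for all } j,\qquad
\frac{u_i(x_i)}{u_i(z_i)}\geq nw_1+1,\qquad
\frac{u_i(y_i)}{u_i(z_i)}\geq nw_2+1.
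\end{equation}
Using lifts of $x$ and $y$, we see that every fixed $n$ is attained at almost
all $i$. For a given $i$, the value $0$ is attained, and every attained value is
at most $A_{R_i}(u_i)$. Let $n_i$ be the largest one, so that $\lim_in_i=\infty$.

From now on $x_i,y_i$ are parameters attaining $n_i$, and $x,y$ are their
limits. By (\ref{attained}) we still have $\frp=(x,y)$ and $w(\fra_j)\geq d_j$.
Since $\fra^c$ is lc at $\frp$, in fact $w(\fra_j)=d_j$. Let
$L_j^0\subset O[x',y']$ be the $O$-module of the initial forms of $w$-degree
$d_j$ of the elements of $\fra_j$, written in new variables $x',y'$ of weights
$w_1,w_2$.

Consider the marked germs
$$P'_i=\big(R'_i,\,z_i,\,z_i^{-n_id_j}\fra_{j,i}R'_i\big),
\qquad R'_i=R_i\langle n_i\rangle,$$
with parameters $x'_i=x_i/z_i^{n_iw_1}$ and $y'_i=y_i/z_i^{n_iw_2}$. The $u_i$
are admissible over the $R'_i$, and
\begin{equation}\label{shift}
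\lambda^{P_i}_{e',q'}(u_i)=\lambda^{P'_i}_{e',\,q'-n_i\sigma(e')}(u_i).
\end{equation}
Let $P'=(R',z,\fra'_j)$ be their limit. The induced map $R\to R'$ kills $x$ and
$y$, and it gives an isomorphism $O\llb x',y'\rrb\simeq R'$.

By (\ref{attained}), for $f_i\in\fra_{j,i}$ we can write
$$z_i^{-n_id_j}f_i=\sum_{a,b}g_{ab,i}\,(x'_i)^a(y'_i)^b\,
z_i^{\,n_i\max\{aw_1+bw_2-d_j,\,0\}},\qquad g_{ab,i}\in R_i,$$
where $(a,b)$ runs over a fixed finite set. The limit of this expression is a
polynomial in $O[x',y']$ of degree $\leq d_j$, whose part of degree $d_j$ is the
initial form of that degree of $\lim_if_i$. These polynomials form an $O$-module
$L_j$. It generates $\fra'_j$, as one checks modulo each power of the maximal
ideal, and $L_j^0$ consists of the parts of degree $d_j$ of its elements.

\emph{Step 2. Degeneration.} We claim that for every admissible $u'$ over $R'$
there is an admissible $u^0$ over $R'$ with
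\begin{equation}\label{degenerate}
A_{R'}(u^0)\leq A_{R'}(u'),\qquad u^0(z)=u'(z),\qquad
u^0(L_j^0)\geq u'(\fra'_j).
\end{equation}
Take $N\gg 0$, and let $C\subseteq J_N$ be given by Proposition~\ref{jets}~i).
In the presentation of $R'=O\llb x',y'\rrb$ we choose $g$ to be a series in $z$
alone. Let $s\in k^*$ act on $J_N$ by multiplying the digits of $x'$ and $y'$ by
$s^{w_1}$ and $s^{w_2}$. This does not change the ring $V$. Let
$Z\subseteq\AAA^1\times J_N$ be the closure of
$\{(s,s\cdot\gamma)\mid s\neq 0,\ \gamma\in C\}$, an irreducible set of
dimension $\dim C+1$.

If $f=\sum_lf_l\in L_j$ is the decomposition by degree, then
$\sum_l[s]^{d_j-l}f_l$ takes at $(s,s\cdot\gamma)$ the value
$[s]^{d_j}\gamma(f)$. It therefore has order at least $u'(\fra'_j)$ on all of
$Z$. Similarly, $x'$, $y'$ and $z$ have order at least $u'(z)$ on $Z$. Letting
$s$ tend to zero for a general $\gamma\in C$, we get a point of $Z\cap(s=0)$ at
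which $z$ has order exactly $u'(z)$. A component of $Z\cap(s=0)$ through this
point has dimension $\dim C$. Applying Proposition~\ref{jets}~ii) to it proves
the claim.

Consider next the marked germs $(R\langle n\rangle,z,z^{-nd_j}\fra_j)$, indexed
by $n$. By the computation in Step 1, their limit is $O^*\llb x',y'\rrb$ with
the ideals generated by the $L_j^0$, where $O^*$ is the limit of the constant
sequence $O$. We extend $u^0$ to this ring by (F2), and apply
Corollary~\ref{lift}. For arbitrarily large $n$, we obtain an admissible
valuation $u$ over $R\langle n\rangle$ such that
\begin{equation}\label{back}
\lambda^P_{e',q'}(u)\leq\lambda^{P'}_{e',\,q'-n\sigma(e')}(u')
\quad\text{for all }\,e'\in\RR^r_{\geq 0}\,\text{ and }\,q'\in\RR.
\end{equation}

\emph{Step 3. The sequence $(P'_i,u_i)_i$ is a counterexample.} Since $\fra^c$
is lc at $\frp$, a log resolution shows that there is $h\in R\smallsetminus\frp$
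with $A_R(u)-c\,u(\fra)+u(h)\geq 0$ for all divisorial $u$. Let $b$ be the order
of $h$ in $O$. If $n>b$ and $u$ is admissible over $R\langle n\rangle$, then
$u(h)=b\,u(z)$, hence $\lambda^P_{ce,-b}(u)\geq 0$. As $\sigma(ce)=0$, it
follows from (\ref{back}) that
\begin{equation}\label{lcc}
P'\ \text{ is }\ (ce,-b)\text{-lc}.
\end{equation}

If $c=1$, put $q_1=q$, and if $c>1$, put $q_1=-b$. Then $P'$ is $(e,q_1)$-lc, by
(\ref{back}) in the first case and by (\ref{lcc}) in the second. For $e'\leq e$
we have $\sigma(e')\geq\sigma(e)\geq 0$, and $\sigma(e)>0$ when $c>1$. Thus for
almost all $i$ we have $q'-n_i\sigma(e')\leq q_1$ for all $e'\leq e$ and
$q'\leq q$.

Suppose that some $u'$ satisfies the conclusion of the proposition for
$(P'_i,u_i)_i$ and $q_1$. Fix $n$ and $u$ as in (\ref{back}). Using
(\ref{shift}) and $n_i\geq n$, we get for almost all $i$
$$\lambda^{P_i}_{e',q'}(u_i)\geq\lambda^{P'}_{e',\,q'-n_i\sigma(e')}(u')
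\geq\lambda^{P'}_{e',\,q'-n\sigma(e')}(u')\geq\lambda^P_{e',q'}(u),$$
contrary to our assumption. Hence $(P'_i,u_i)_i$ is a counterexample.

Let $\frp'$ be its kernel and $(c',\rho')$ its type. By (\ref{lcc}) and
Lemma~\ref{punctual} we have $c'\geq c$. The maximality of $(c,\rho)$ now gives
$c'=c$ and $\rho'\leq\rho$.

\emph{Step 4. Rigidity.} Let $K$ be the fraction field of $O$. The ring
$R'/\frp'$ is finite over $O$, so $\frp'$ determines a closed point $Q$ of
$\Spec K[x',y']$, with the same completed local ring. We apply
Lemma~\ref{rigid} to the spaces $L_j\otimes_OK$, with exponents $ce_j$ and with
all degrees divided by $w_2$.

Let us check its hypothesis when $\rho>1$. Let $(x')^{a_j}(y')^{b_j}$ be the
monomial with largest $a_j$ that occurs in $L^0_j$. Slopes slightly smaller than
$\rho$ do not compute $c$, hence $c\sum_je_ja_j>1$. Since
$c\sum_je_j(\rho a_j+b_j)=1+\rho$, we get $c\sum_je_jb_j<1$, as required.

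We conclude that $Q$ is defined by $X=x'-\varphi(y')$ and $Y=y'-\beta$, where
$\varphi=\sum_{l<\rho}\varphi_l\cdot(y')^l$ has coefficients in $K$. Since
$R'/\frp'=O$, both $\beta$ and $\varphi(\beta)$ lie in $zO$. Every $f\in L_j$ is
of the form $F(X,Y)$, with $F$ homogeneous of degree $d_j$. Here $F(x',y')$ is
the part of degree $d_j$ of $f$, so $F$ has coefficients in $O$.

\emph{Step 5. The contradiction.} Choose $m\geq 0$ such that all $z^m\varphi_l$
lie in $O$. We lift elements of $O$ first to $R$ and then to the $R_i$, and in
this way we get $\beta_i\in R_i$ and $\varphi_{l,i}\in z_i^{-m}R_i$. Put
$X_i=x'_i-\varphi_i(y'_i)$ and $Y_i=y'_i-\beta_i$, and let
\begin{align*}
\tilde x_i&=z_i^{n_iw_1}X_i
=x_i-\sum_{l<\rho}\varphi_{l,i}\,z_i^{n_i(w_1-lw_2)}y_i^l,\\
\tilde y_i&=z_i^{n_iw_2}Y_i=y_i-\beta_iz_i^{n_iw_2}.
\end{align*}
Since $w_1-lw_2\geq 1$, for almost all $i$ these are elements of $R_i$,
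congruent to $x_i$ and $y_i$ modulo $z_i^{n_i-m}$. We show that the regular
parameters $\tilde x_i,\tilde y_i,z_i$ attain $n_i+M$, where $M=m+1$. As $z^mX$
and $Y$ lie in $\frp'$, the last two conditions in (\ref{attained}) hold for
almost all $i$.

Let $\mu_i$ be the valuation $\nu_{n_i+M}$ in the new parameters. We have
$\mu_i(X_i)=Mw_1$ and $\mu_i(Y_i)=Mw_2$. Both $\mu_i(x_i)$ and $\mu_i(y_i)$ tend
to infinity, so the value of $\mu_i$ on the lifts of an element of $O$ tends to
the order of that element. The formulas
$$y'_i=Y_i+\beta_i,\qquad
x'_i=X_i+\varphi_i(\beta_i)+\big(\varphi_i(\beta_i+Y_i)-\varphi_i(\beta_i)\big)$$
and the inequality $Mw_2>m$ now show that $\mu_i$ dominates $R'_i$ for almost
all $i$.

Choose $f_i\in\fra_{j,i}$ with $\mu_i(f_i)=\mu_i(\fra_{j,i})$, and write the
limit of $z_i^{-n_id_j}f_i$ as $F(X,Y)$. After multiplication by a fixed power
of $z_i$, the differences $z_i^{-n_id_j}f_i-F_i(X_i,Y_i)$ lie in $R'_i$ and have
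limit zero. Hence their values under $\mu_i$ tend to infinity. Since
$\mu_i(F_i(X_i,Y_i))\geq Md_j$, we get $\mu_i(\fra_{j,i})\geq(n_i+M)d_j$ for
almost all $i$. This contradicts the maximality of $n_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose that for every $i$ there are a ring $R_i$ and an $\RR$-ideal
$\fra_{(i)}=\prod_j\fra_{j,i}^{e_{j,i}}$ as in the statement, such that no
divisor with $k_E+1\leq i$ computes $\mld(\fra_{(i)})$. By (F2) we may replace
$R_i$ by the completion of its strict henselization, which is a germ. We may
assume that all $\fra_{j,i}$ are proper ideals. For $i\geq 3$ we then have
$\sum_je_{j,i}\leq 3$, since otherwise the blow-up of $\frm_i$ computes the
minimal log discrepancy. After passing to a subsequence, the number $r$ of
factors is constant, and each sequence $(e_{j,i})_i$ is nondecreasing, with
limit $e_j$. Let $R$ and $\fra_j$ be the limits of the rings and of the ideals.

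Suppose first that some divisor $E$ centered at $\frm$ satisfies
$k_E+1<\sum_je_j\ord_E(\fra_j)$. This is the case if some $\fra_j$ is zero.
Choosing $z$ such that $\ord_E$ is admissible, we get from Corollary~\ref{lift}
divisors $E_i$ with $k_{E_i}=k_E$ and $a_{E_i}(\fra_{(i)})<0$ for almost all
$i$. This is a contradiction.

If there is no such $E$, let $u_i$ be the valuation of a divisor computing
$\mld(\fra_{(i)})$, and choose $z_i$ such that $u_i$ is admissible. The limit of
the resulting marked germs is $(e,0)$-lc. Let $u$ be given by
Proposition~\ref{key}, and let $h\cdot\ord_{E_i}$ be its lifts from
Corollary~\ref{lift}. Taking $e'=(e_{j,i})_j$ and $q'=0$ in (\ref{goal}), we get
$$0\leq h\cdot a_{E_i}(\fra_{(i)})\leq A_{R_i}(u_i)-u_i(\fra_{(i)})$$
for almost all $i$. Hence $E_i$ computes $\mld(\fra_{(i)})$. Since
$k_{E_i}+1\leq A_R(u)$, this is again a contradiction.
\end{proof}

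\begin{proof}[Proof of Corollary~\ref{cor_main}]
The finite sums of elements of $I$ form a DCC set. Therefore, for every $\ell$,
the numbers $a_E(\fra)$ with $k_E+1\leq\ell$ form an ACC set. Together with
Theorem~\ref{main}, this gives i).

For ii), suppose that the thresholds $t_i$ of $(\fra_{(i)},\frb_{(i)})$ are
strictly increasing, and choose $s_i\in(t_i,t_{i+1})$. The set
$I\cup\bigcup_is_iI$ satisfies the DCC. By the theorem, there are divisors $E_i$
centered at the closed points, with $k_{E_i}$ bounded and
$a_{E_i}(\fra_{(i)}\frb_{(i)}^{s_i})<a$. The numbers
$$\frac{a_{E_i}(\fra_{(i)})-a}{\ord_{E_i}(\frb_{(i)})}\in[t_i,s_i)$$
are strictly increasing. This is impossible, since the numerators are
nonnegative and lie in an ACC set, while the denominators lie in a DCC set.

For iii), take $N>\ell/\min I$, with $\ell$ as in the theorem. Let $E$ compute
$\mld(\fra)$, with $k_E+1\leq\ell$. If $\ord_E(\fra_j)\geq N$ for some $j$, then
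also $\ord_E(\frb_j)\geq N$, and both minimal log discrepancies are $-\infty$.
Otherwise $\ord_E(\fra_j)=\ord_E(\frb_j)$ for all $j$. In both cases
$\mld(\frb)\leq\mld(\fra)$, and we conclude by symmetry.
\end{proof}

\begin{remark}
The assumption on the dimension was used in two ways. It provides log
resolutions, and it ensures that the kernel $\frp$ has height at most two, so
that the threshold at $\frp$ is controlled by monomial valuations.
Proposition~\ref{jets} holds in every dimension, but our argument does not give
Theorem~\ref{main} in dimension four or higher.
\end{remark}

\begin{thebibliography}{dFEM}

\bibitem[Abh]{Abh}
S.~Abhyankar, On the valuations centered in a local domain,
Amer. J. Math. \textbf{78} (1956), 321--348.

\bibitem[CL]{CL}
W.~Chen and K.-H.~S.~Lin, On the ACC for minimal log discrepancies for bounded
generalized sub-pairs, arXiv:2609.20515.

\bibitem[CJS]{CJS}
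V.~Cossart, U.~Jannsen and S.~Saito, \emph{Desingularization: invariants and
strategy. Application to dimension 2}, Lecture Notes in Math. 2270, Springer,
2020.

\bibitem[CP]{CP}
V.~Cossart and O.~Piltant, Resolution of singularities of arithmetical
threefolds, J. Algebra \textbf{529} (2019), 268--535.

\bibitem[dFEM]{dFEM}
T.~de Fernex, L.~Ein and M.~Musta\c{t}\u{a}, Shokurov's ACC Conjecture for log
canonical thresholds on smooth varieties, Duke Math. J. \textbf{152} (2010),
93--114.

\bibitem[dFM]{dFM}
T.~de Fernex and M.~Musta\c{t}\u{a}, Limits of log canonical thresholds,
Ann. Sci. \'{E}c. Norm. Sup\'{e}r. (4) \textbf{42} (2009), 491--515.

\bibitem[ELM]{ELM}
L.~Ein, R.~Lazarsfeld and M.~Musta\c{t}\u{a}, Contact loci in arc spaces,
Compos. Math. \textbf{140} (2004), 1229--1244.

\bibitem[EMY]{EMY}
L.~Ein, M.~Musta\c{t}\u{a} and T.~Yasuda, Jet schemes, log discrepancies and
inversion of adjunction, Invent. Math. \textbf{153} (2003), 519--535.

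\bibitem[Gre]{Gre}
M.~J.~Greenberg, Schemata over local rings, Ann. of Math. (2) \textbf{73}
(1961), 624--648.

\bibitem[HL]{HL}
J.~Han and Y.~Luo, On boundedness of divisors computing minimal log
discrepancies for surfaces, arXiv:2005.09626.

\bibitem[Ish1]{Ish1}
S.~Ishii, The minimal log discrepancies on a smooth surface in positive
characteristic, arXiv:1905.12792.

\bibitem[Ish2]{Ish2}
S.~Ishii, Liftings of ideals in positive characteristic to those in
characteristic zero: low dimension, arXiv:2410.15291.

\bibitem[IR]{IR}
S.~Ishii and A.~Reguera, Singularities in arbitrary characteristic via jet
schemes, arXiv:1510.05210.

\bibitem[Kaw1]{Kaw1}
M.~Kawakita, Divisors computing the minimal log discrepancy on a smooth surface,
arXiv:1606.01611.

\bibitem[Kaw2]{Kaw2}
M.~Kawakita, On equivalent conjectures for minimal log discrepancies on smooth
threefolds, arXiv:1803.02539.

\bibitem[Kaw3]{Kaw3}
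M.~Kawakita, Minimal log discrepancies on smooth threefolds, arXiv:2312.13599.

\bibitem[Kaw4]{Kaw4}
M.~Kawakita, Minimal log discrepancies on a fixed threefold, arXiv:2412.03006.

\bibitem[Kol1]{Kol1}
J.~Koll\'{a}r, Which powers of holomorphic functions are integrable?,
arXiv:0805.0756.

\bibitem[Kol2]{Kol2}
J.~Koll\'{a}r, \emph{Singularities of the minimal model program}, Cambridge
Tracts in Mathematics 200, Cambridge University Press, 2013.

\bibitem[Mac]{Mac}
D.~Maclagan, Antichains of monomial ideals are finite, Proc. Amer. Math. Soc.
\textbf{129} (2001), 1609--1615.

\bibitem[MN]{MN}
M.~Musta\c{t}\u{a} and Y.~Nakamura, A boundedness conjecture for minimal log
discrepancies on a fixed germ, arXiv:1502.00837.

\bibitem[Sch]{Sch}
H.~Schoutens, \emph{The use of ultraproducts in commutative algebra}, Lecture
Notes in Math. 1999, Springer, 2010.

\bibitem[Sho]{Sho}
V.~V.~Shokurov, Letters of a bi-rationalist V: Mld's and termination of log
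flips, Proc. Steklov Inst. Math. \textbf{246} (2004), 315--336.

\end{thebibliography}
\end{document}
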